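\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\GG}{\mathbf G}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Zero-two law for Radon transforms]
{Zero-two law for spherical means and Radon transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(T_s)$ be a smooth family of averages over submanifolds, with mutually
singular kernels, which satisfies the curvature condition of Christ, Nagel,
Stein and Wainger. We show that on $L^p$ with values in a Banach space $X$ the
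estimate $\limsup_{s\to s_0}\|T_s-T_{s_0}\|<2$ implies H\"older continuity in
the operator norm, and that it holds precisely when $X$ has nontrivial type.
We further prove that the smoothing theorem for curved Radon transforms holds
with values in every space of nontrivial type, and in no other space. No group
invariance is assumed, and the curvature may vanish to any finite order.
Applications are given to Lie group representations, to mean ergodic theorems,
and to wave and transport equations.
\end{abstract}

\maketitle

\section{Introduction}

Let $(C(t))_{t\in\R}$ be a strongly continuous cosine family on a Banach
space. The \emph{zero-two law} of Schwenninger and Zwart \cite{SZ} states that
\begin{equation}\label{eq:SZ}
 \limsup_{t\to0}\|C(t)-I\|<2\quad\text{implies}\quad
 \lim_{t\to0}\|C(t)-I\|=0 .
\end{equation}
Before their work this was known on UMD spaces \cite{Fackler}, and with $3/2$
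in place of $2$ on all spaces \cite{Arendt}. Afterwards Chojnacki and Esterle
removed the continuity assumption, see \cite{Esterle}. For cosine families the
geometry of the Banach space has thus turned out to be irrelevant.

The basic cosine family is d'Alembert's, $C(t)f(x)=\frac12(f(x+t)+f(x-t))$. It
is the mean over a sphere in dimension one. In higher dimensions the wave
equation is again solved by spherical means, and here we look for the
corresponding law. On a closed Riemannian manifold $M$ let
\begin{equation}\label{eq:means}
 \cM_tf(x)=\int_{S_xM}f(\exp_x tv)\,dv ,
\end{equation}
where $dv$ is the uniform probability measure on the unit sphere of $T_xM$.
These operators are contractions on $L^p(M;X)$ for every Banach space $X$. We
ask whether, at a radius $t>0$, a jump of size less than $2$ forces norm
continuity, and for which spaces $X$ this happens.

We answer both questions for general Radon transforms, such as
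\begin{equation}\label{eq:radon}
 Tf(y)=\int f(\gamma(y,u))\,w(y,u)\,du .
\end{equation}
The manifold of pairs $(y,u)$ carries the two foliations $y=\text{const}$ and
$\gamma=\text{const}$. The transform is called \emph{curved} if the vector
fields tangent to them satisfy H\"ormander's bracket condition. This is the
curvature condition of Christ, Nagel, Stein and Wainger \cite{CNSW}, in its
double fibration form, see also \cite{TW}. A family is called
\emph{stochastic} if, like \eqref{eq:means}, it consists of averages preserving
a probability measure. Precise definitions are given in Section~\ref{sec:2}.

\begin{Theorem}\label{thm:A}
Let $(T_s)$ be a smooth stochastic family of Radon transforms on a closed
manifold $M$, with mutually singular kernels, which is curved at $s_0$. Let
$X$ be a Banach space and $1<p<\infty$. Then on $L^p(M;X)$ the inequality
\begin{equation}\label{eq:gap}
 \limsup_{s\to s_0}\|T_s-T_{s_0}\|<2
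\end{equation}
implies that $\|T_s-T_{s_0}\|=O(|s-s_0|^\varepsilon)$ for some
$\varepsilon>0$. Moreover, \eqref{eq:gap} holds if and only if $X$ has
nontrivial type.
\end{Theorem}

The theorem applies to \eqref{eq:means} whenever $\dim M\ge2$ and $t>0$ is
smaller than the injectivity radius. Curvature cannot be dispensed with. On
the circle, $\cM_t$ is a cosine family with eigenvalues $\cos(nt)$. Taking $n$
large with $\cos(nt)$ close to $1$, and $s=t+\pi/n$, we see that the jump
equals $2$ at every $t$ and for every $X\neq\{0\}$.

Instead of moving the submanifolds, we may translate the function $Tf$. The law
then becomes a gain of derivatives.

\begin{Theorem}\label{thm:B}
Let $T:L^p(M;X)\to L^p(\R^n;X)$ be a curved Radon transform, $1<p<\infty$. If
$X$ has nontrivial type, then there are $C,\varepsilon>0$ with
\begin{equation}\label{eq:smooth}
 \|Tf(\cdot+y)-Tf\|_p\le C|y|^\varepsilon\|f\|_p,\qquad y\in\R^n .
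\end{equation}
Conversely, if $T\ne0$ has a nonnegative weight and integrates over
submanifolds of positive codimension, then \eqref{eq:smooth} implies that $X$
has nontrivial type.
\end{Theorem}

In particular $T$ maps $L^p(M;X)$ into $W^{\varepsilon',p}(\R^n;X)$ for
$\varepsilon'<\varepsilon$. For $X=\mathbb C$ this is the smoothing theorem of
\cite{CNSW}. By interpolation it extends to complex interpolation spaces
between a Hilbert space and an arbitrary space. All of these are
superreflexive, whereas a space of nontrivial type need not even be reflexive.

Beyond such spaces the problem has been studied for particular operators on
homogeneous spaces, because of strong property (T). Lafforgue \cite{Laf1} based
this property of $\mathrm{SL}_3(\R)$ on the H\"older continuity of the circular
means on the round sphere $S^2$. In \cite{Laf2} he treated the non-archimedean
analogue for all spaces of nontrivial type. De la Salle \cite{dlS1} obtained
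the estimate on $S^2$ under conditions on type and cotype, and expected
nontrivial type to suffice, see \cite{dlS2}. Oppenheim \cite{Opp}, and de Laat
and de la Salle \cite{dLdlS}, estimated products of averages in nilpotent
groups by uniform convexity. The closest earlier result is the recent theorem
of Yao \cite{Yao} that $\mathrm{SL}_3(\R)$ has strong property (T) for spaces
of nontrivial type, and we claim no novelty for the round sphere. What is new
here is that the scalar curvature condition alone suffices, for arbitrary
variable coefficients and brackets of arbitrary length.

Both theorems come from a bilinear form of H\"ormander's theorem \cite{Hor},
Theorem~\ref{thm:bilinear}. In it the vector fields are divided between a
function with values in $X$ and one with values in $X^*$. Several ideas in its
proof are borrowed. Comparing characters with random signs goes back to
Bourgain \cite{Bou}. Gaining a fixed factor at each of many scales is the
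mechanism of \cite{Laf2,Opp}, and we arrange it as in decoupling theory
\cite{BD}. The induction on brackets is modelled on Kohn's \cite{Kohn}, with a
functional on symbols in the role of a defect measure \cite{Ger}. The exponents
we obtain are small, and we do not try to optimize them.

Section~\ref{sec:2} contains the proofs of Theorems~\ref{thm:A}
and~\ref{thm:B}. In Section~\ref{sec:3} we transfer them to representations of
Lie groups, obtain a law at infinity by scaling, and return to the wave
equation. Banach spaces are complex, $1<p<\infty$, and $p'$ is the conjugate
exponent. For functions with values in $X$ and $X^*$ we write
$\langle F,G\rangle=\int\langle F(x),G(x)\rangle\,dx$. The support of the
Fourier transform of $f$ is denoted by $\spec f$.

\section{The zero-two law for Radon transforms}\label{sec:2}

We start with the definitions. All manifolds are smooth, without boundary, and
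equipped with a smooth positive density.

\begin{definition}\label{def:radon}
Let $\alpha:Z\to M$ and $\beta:Z\to M'$ be submersions, and let
$w\in C_c^\infty(Z)$ be real. The \emph{Radon transform}
$T:L^p(M;X)\to L^p(M';X)$ with weight $w$ integrates $w\cdot(f\circ\alpha)$ over
the fibres of $\beta$, that is,
\begin{equation}\label{eq:defT}
 \langle Tf,g\rangle=\int_Z\langle f\circ\alpha,g\circ\beta\rangle\,w\,dz,
 \qquad g\in L^{p'}(M';X^*).
\end{equation}
Its \emph{kernel} is the image $\kappa$ of $w\,dz$ under $(\alpha,\beta)$.
Positive codimension means that $\dim Z<\dim M+\dim M'$. A family $(T_s)$, with
$s$ in an open subset of $\R^k$, $k\geq1$, is called
\begin{enumerate}
\item \emph{smooth}, if $\alpha_s,\beta_s,w_s$ are smooth in $(s,z)$ and all
 $w_s$ are supported in one compact set $K\subset Z$;
\item \emph{curved at} $s_0$, if the vector fields tangent to the fibres of
 $\alpha_{s_0}$, those tangent to the fibres of $\beta_{s_0}$, and their
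 iterated brackets span $T_zZ$ for every $z\in K$;
\item \emph{stochastic}, if $Z$ and $M=M'$ are compact with total mass one,
 $w_s=1$, and $\alpha_s$ and $\beta_s$ preserve the measures.
\end{enumerate}
A single transform is \emph{curved} if (2) holds with $K=\supp w$.
\end{definition}

A submersion maps the measure $1_K\,dz$ to a measure with bounded density. So
$T$ is bounded by H\"older's inequality, and in the stochastic case it is a
contraction. For \eqref{eq:radon} one takes $\alpha=\gamma$ and $\beta(y,u)=y$.

\begin{definition}
A Banach space $X$ has \emph{nontrivial type} if there are $q>1$ and $C$ such
that $\mathbb E\|\sum_i\pm x_i\|\le C(\sum_i\|x_i\|^q)^{1/q}$ for all finite
sequences in $X$, the signs being independent and uniform. Otherwise it has
\emph{trivial type}.
\end{definition}

We use the following facts, see \cite[Chapter 7]{HNVW}. If $X$ has nontrivial
type, then so do $X^*$ and $L^p(\R^d;X)$, the latter with constants independent
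of $d$. If $X$ has trivial type, then for all $n$ and $\eta>0$ there are
$x_1,\dots,x_n\in X$ with
\begin{equation}\label{eq:l1}
 (1-\eta)\sum|c_i|\le\Big\|\sum c_ix_i\Big\|\le\sum|c_i|,\qquad c_i\in\R .
\end{equation}
The easy half of the law is a standard consequence of \eqref{eq:l1}.

\begin{lemma}\label{le:trivial}
Let $X$ have trivial type. Let $T:L^p(M;X)\to L^p(M';X)$ be a bounded operator
whose kernel is a real measure $\kappa$ on a product $K_1\times K_2$ of compact
sets. Then its total variation satisfies
$\|\kappa\|\le|K_1|^{1/p}|K_2|^{1/p'}\|T\|$.
\end{lemma}
\begin{proof}
Take finite Borel partitions $(P_i)$ of $K_1$ and $(Q_j)$ of $K_2$, and put
$f=\sum_i1_{P_i}x_i$ with $x_i$ as in \eqref{eq:l1}. Since
$\int_{Q_j}Tf=\sum_i\kappa(P_i\times Q_j)x_i$, we have
\[
 (1-\eta)\sum_{i,j}|\kappa(P_i\times Q_j)|\le\int_{K_2}\|Tf\|
 \le|K_2|^{1/p'}\|T\|\,|K_1|^{1/p}.
\]
The supremum of the double sum over all partitions is $\|\kappa\|$.
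\end{proof}

From here up to and including Theorem~\ref{thm:holder}, $X$ has nontrivial
type and $E=L^p(\R^d;X)$. This assumption enters only through the next lemma,
which we apply both to $(X,p)$ and to $(X^*,p')$.

\begin{lemma}\label{le:step}
There is an integer $B\ge2$, depending only on $X$ and $p$, with the following
property. If $a\in\R^d$, and $f_1,\dots,f_B\in E$ satisfy
$\spec f_j\subset\{\xi:|a\cdot\xi-j|\le2\}$, then
\[
 \Big\|\frac1B\sum_{j=1}^Bf_j\Big\|\le\frac12\max_j\|f_j\| .
\]
\end{lemma}
\begin{proof}
As $E$ has nontrivial type, there is an $n$ such that any $n$ vectors in its
unit ball have a signed sum of norm at most $n/8$. Put $R=100$ and $B=R^n$.
Assume that $\|f_j\|\le1$, and set $f_j=0$ for $j\notin\{1,\dots,B\}$. Let
$U(s)f=f(\cdot+sa)$. For $g\in L^{p'}(\R^d;X^*)$ the bounded function
$s\mapsto e^{-ijs}\langle U(s)f_j,g\rangle$ has its spectrum in $[-2,2]$. Hence
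Bernstein's inequality gives
\begin{equation}\label{eq:bern}
 \|U(s)f_j-e^{ijs}f_j\|\le2|s| .
\end{equation}

Fix $k\in\mathbb Z$, and choose $\sigma_l\in\{0,1\}$ with
$\|\sum_{l=1}^n(-1)^{\sigma_l}f_{k+R^l}\|\le n/8$. Put
$s=\pi\sum_l\sigma_lR^{-l}$. Then $0\le s\le\pi/99$. Because $R$ is even,
$sR^l-\pi\sigma_l\in2\pi\mathbb Z+[0,\pi/99]$. So by \eqref{eq:bern},
\[
 \|U(s)f_{k+R^l}-e^{iks}(-1)^{\sigma_l}f_{k+R^l}\|\le3\pi/99<1/8 .
\]
Since $U(s)$ is an isometry, it follows that $\|\sum_lf_{k+R^l}\|\le n/4$. We
add these inequalities for the $2B$ values $1-B\le k\le B$. Every $f_j$ then
occurs exactly $n$ times, and so $n\|\sum_jf_j\|\le Bn/2$.
\end{proof}

Repeating this gain over many scales yields a power saving. For
$m(\xi)=\int k(y)e^{iy\cdot\xi}dy$ we write $\|m\|_W=\|k\|_{L^1}$ and
$m(hD)f=\int k(y)f(\cdot+hy)\,dy$. This operator has norm at most $\|m\|_W$.

\begin{lemma}\label{le:dec}
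Let $v\in C^2([0,1];\R^d)$ with $|v'|,|v''|\le L$, where $L\ge1$. For
$0<\rho,\delta\le1$ put
\[
 \Omega_t=\{\xi:\ |\xi|\le4,\ |\xi\cdot v(t)|\le\rho,\
 |\xi\cdot v'(t)|\ge\delta\}.
\]
There are $\theta\in(0,1]$, depending only on $X$ and $p$, and $C$, depending
also on $d$ and $L$, such that the following hold.
\begin{enumerate}
\item If $t\mapsto f_t$ belongs to $L^p([0,1];E)$ and
 $\spec f_t\subset\Omega_t$, then
 \[
  \Big\|\int_0^1f_t\,dt\Big\|\le C\delta^{-d-2}\rho^\theta
  \Big(\int_0^1\|f_t\|^pdt\Big)^{1/p}.
 \]
\item If $t\mapsto m_t$ is continuous for $\|\cdot\|_W$, with
 $\|m_t\|_W\le1$ and $\supp m_t\subset\Omega_t$, then for all $f\in E$ and $h>0$
 \[
  \Big(\int_0^1\|m_t(hD)f\|^pdt\Big)^{1/p}\le C\delta^{-d-2}\rho^\theta\|f\| .
 \]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Item 1.} Let $\theta_0=\log2/\log B$. We first assume that $\|f_t\|\le1$
for all $t$, and show that
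\begin{equation}\label{eq:sup}
 \Big\|\int_0^1f_t\,dt\Big\|\le C\delta^{-d-2}\rho^{\theta_0}.
\end{equation}
Put $\eta=\delta/((4\sqrt d+8)LB)$. Choose $\zeta\in C_c^\infty((-1,1)^d)$ whose
integer translates add up to one. The multipliers $\zeta(\xi/\eta-k)$,
$k\in\mathbb Z^d$, all have the norm $\|\zeta\|_W$, and at most $C\delta^{-d}$
of them meet the ball $|\xi|\le4$. So we may assume that all the sets
$\spec f_t$ lie in one set of diameter $2\sqrt d\,\eta$, and prove
\eqref{eq:sup} with $\delta^{-2}$ in place of $\delta^{-d-2}$.

Divide $[0,1]$ into intervals of equal length between $\eta/2$ and $\eta$. Let
$I$ be one of them on which $f_t$ is not identically zero. Pick $t_0\in I$ and
$\xi_0\in\spec f_{t_0}$, and let $b=\xi_0\cdot v'(t_0)$. Then $|b|\ge\delta$,
and for every $\xi$ in any of the spectra
\begin{equation}\label{eq:narrow}
 |\xi\cdot v'(\tau)-b|\le(2\sqrt d+4)L\eta=\frac{\delta}{2B},\qquad\tau\in I .
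\end{equation}
For an interval $J\subset I$ let $f_J$ be the mean of $f_t$ over $J$. Suppose
that $J=[u,u+\ell]$ with $\ell\ge2B\rho/\delta$, and divide it into consecutive
intervals $J_1,\dots,J_B$ of equal length. Let $t\in J_j$ and
$\xi\in\spec f_t$. From
$-\xi\cdot v(u)=-\xi\cdot v(t)+\int_u^t\xi\cdot v'(\tau)\,d\tau$ and
\eqref{eq:narrow} we get
\[
 \Big|-\xi\cdot v(u)-\frac{bj\ell}B\Big|
 \le\rho+\frac{\delta\ell}{2B}+\frac{|b|\ell}B\le\frac{2|b|\ell}B .
\]
With $a=-Bv(u)/(b\ell)$ this shows that
$\spec f_{J_j}\subset\{|a\cdot\xi-j|\le2\}$. Hence Lemma~\ref{le:step} gives
$\|f_J\|\le\frac12\max_j\|f_{J_j}\|$.

Let $k\ge0$ be the least integer with $|I|B^{-k}<2B\rho/\delta$. Applying the
last inequality $k$ times, we find
\[
 \|f_I\|\le2^{-k}=B^{-k\theta_0}
 \le\Big(\frac{2B\rho}{\delta|I|}\Big)^{\theta_0}\le C\delta^{-2}\rho^{\theta_0}.
\]
Averaging over the intervals $I$ proves \eqref{eq:sup}.

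Now let $\int\|f_t\|^pdt=1$ and $\lambda=\rho^{-\theta_0/p}$. By \eqref{eq:sup},
the $t$ with $\|f_t\|\le\lambda$ contribute at most
$C\delta^{-d-2}\rho^{\theta_0}\lambda$. The others contribute at most
$\lambda^{1-p}$. This proves item 1 with the exponent $\theta_0/p'$.

\emph{Item 2.} By a dilation we may take $h=1$. For $t\mapsto g_t$ in
$L^{p'}([0,1];L^{p'}(\R^d;X^*))$ we have
\[
 \int_0^1\langle m_t(D)f,g_t\rangle\,dt
 =\Big\langle f,\int_0^1m_t(-D)g_t\,dt\Big\rangle .
\]
The sets $\Omega_t$ are symmetric, so item 1 for $(X^*,p')$ applies to the last
integral. Since such families $g_t$ are norming, item 2 follows. We let
$\theta$ be the smaller of the two exponents.
\end{proof}

To pass to variable coefficients we need a rudimentary symbolic calculus. Up to
Theorem~\ref{thm:bilinear}, a \emph{vector field} is a smooth real vector field
on $\R^d$ which is bounded together with all its derivatives. Constants may
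depend on $X$, $p$, $d$ and on these bounds. They do not depend on the
parameter $h\in(0,1]$.

A \emph{symbol} is a smooth function $a(x,\xi)$ on $\R^d\times\R^d$ which is
bounded with all its derivatives and vanishes for $|\xi|\ge4$. We fix $N=d+4$,
write $\|a\|_N$ for the $C^N$ norm, and put
$\|a\|_W=\sup_x\|a(x,\cdot)\|_W$. If
$a(x,\xi)=\int k_a(x,y)e^{iy\cdot\xi}dy$, then we define
\[
 \Op(a)F(x)=\int k_a(x,y)F(x+hy)\,dy .
\]
Integration by parts shows that
\begin{equation}\label{eq:kernel}
 |k_a|+|\nabla_xk_a|+|\nabla_yk_a|\le C\|a\|_N(1+|y|)^{-d-3}.
\end{equation}
We write $a^-(x,\xi)=a(x,-\xi)$. To a vector field $V$ we associate
\[
 \sigma_V(x,\xi)=\xi\cdot V(x),\qquad
 \widetilde V=V(x)\cdot\nabla_x-(DV(x)^T\xi)\cdot\nabla_\xi .
\]
Then $\widetilde Y\sigma_V=\sigma_{[Y,V]}$. Below, $F$ and $G$ are smooth
compactly supported functions with values in $X$ and $X^*$, respectively.

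\begin{lemma}\label{le:calc}
For a symbol $a$ and a vector field $V$ the following hold.
\begin{enumerate}
\item $|\langle\Op(a)F,G\rangle-\langle F,\Op(a^-)G\rangle|
 \le Ch\|a\|_N\|F\|_p\|G\|_{p'}$.
\item $\|\Op(a\sigma_V)F\|_p\le Ch\|a\|_N(\|F\|_p+\|VF\|_p)$.
\item $\|V\Op(a)F-\Op(a)VF-\Op(\widetilde Va)F\|_p\le Ch\|a\|_N\|F\|_p$.
\item Let $(a_t)_{0\le t\le1}$ be a continuous family of symbols with
 $\|a_t\|_N\le A_1$. Suppose that
 $\int_0^1\|a_t(x_0,hD)f\|_p^p\,dt\le A_0^p\|f\|_p^p$ for all $x_0\in\R^d$ and
 $f\in E$. Then
 \[
  \Big(\int_0^1\|\Op(a_t)F\|_p^p\,dt\Big)^{1/p}\le C(A_0+h^{1/2}A_1)\|F\|_p .
 \]
 In particular, $\|\Op(a)\|\le C(\|a\|_W+h^{1/2}\|a\|_N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $k=k_a$. By Minkowski's inequality, an operator of the form
$F\mapsto\int e(x,y)F(x+hy)\,dy$ has norm at most $\int\sup_x|e(x,y)|\,dy$. We
apply this to each error term, together with \eqref{eq:kernel}.

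\emph{Item 1.} After a change of variables, the transpose of $\Op(a)$ has the
kernel $k(x+hy,-y)$, while $\Op(a^-)$ has the kernel $k(x,-y)$. They differ by
at most $Ch\|a\|_N(1+|y|)^{-d-2}$.

\emph{Item 2.} Integrating by parts, we see that $F\mapsto h\Op(a)VF$ has the
kernel $-\dv_y(k(x,y)V(x+hy))$. Up to $Ch\|a\|_N(1+|y|)^{-d-2}$ this equals
$-V(x)\cdot\nabla_yk$, which is the kernel of $i\Op(a\sigma_V)$. It remains to
use $\|\Op(a)\|\le C\|a\|_N$.

\emph{Item 3.} In the same way, $V\Op(a)-\Op(a)V$ has the kernel
\[
 V(x)\cdot\nabla_xk+\dv_y\Big(k(x,y)\,\frac{V(x+hy)-V(x)}h\Big).
\]
The difference quotient equals $DV(x)y$ up to a term of size $Ch|y|^2$, whose
$y$-derivative has size $Ch|y|$. Dropping this term changes the kernel by at
most $Ch\|a\|_N(1+|y|)^{-d-1}$, and leaves the kernel of $\Op(\widetilde Va)$.

\emph{Item 4.} Tile $\R^d$ by cubes $Q$ of side $h^{1/2}$, with centres $x_Q$.
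On $Q$ we compare $\Op(a_t)F$ with $a_t(x_Q,hD)(1_{3Q}F)$. The difference has
the kernel
\[
 k_{a_t}(x,y)-k_{a_t}(x_Q,y)1_{3Q}(x+hy),\qquad x\in Q .
\]
If $x+hy\notin3Q$, then $|y|\ge h^{-1/2}$. Hence this kernel is bounded by
$Ch^{1/2}A_1(1+|y|)^{-d-2}$. For the main term the hypothesis gives
\[
 \int_0^1\sum_Q\|a_t(x_Q,hD)(1_{3Q}F)\|_p^p\,dt\le3^dA_0^p\|F\|_p^p .
\]
The last assertion is the case of a constant family.
\end{proof}

Fix an even $\chi\in C_c^\infty((-1,1))$ with $\chi=1$ on $[-\frac12,\frac12]$.
The next lemma says that a function which is regular along $Y$ cannot
concentrate near the set $\sigma_V=0$, except where $\sigma_{[Y,V]}$ vanishes
too.

\begin{lemma}\label{le:key}
Let $Y,V$ be vector fields, $q=\sigma_V$ and $r=\sigma_{[Y,V]}$. If the symbol
$a$ vanishes for $|\xi|\ge2$, and $0<\rho\le1$, then
\[
 \|\Op(a\,r\,\chi(q/\rho))F\|_p\le
 C\big(\rho^{\theta/N}+h^{1/2}\rho^{-N-1}\big)\|a\|_N(\|F\|_p+\|YF\|_p).
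\]
\end{lemma}
\begin{proof}
Multiplying $Y$ by a small constant, we may assume that $\|DY\|\le\frac12$.
Normalize so that $\|a\|_N=1$ and $\|F\|_p+\|YF\|_p=1$. Put
$\delta=\rho^{\theta/N}\in[\rho,1]$ and $e=h^{1/2}\rho^{-N}$. We write
$a\,r\,\chi(q/\rho)=b'+b$, where
\[
 b'=a\,r\,\chi(r/\delta)\chi(q/\rho),\qquad
 b=a\,r\,(1-\chi(r/\delta))\chi(q/\rho).
\]
Both symbols have $C^N$ norm at most $C\rho^{-N}$. Let $\phi\in C_c^\infty(\R)$,
and let $l$ be real and linear in $\xi$. By Fourier inversion $\phi(l)$ is an
integral of characters in $\xi$. So multiplication by $\phi(l)$ increases
$\|\cdot\|_W$ at most by a factor which depends only on $\phi$. Since
$r\chi(r/\delta)=\delta\phi(r/\delta)$ with $\phi(s)=s\chi(s)$, we obtain
$\|b'\|_W\le C\delta$ and $\|b\|_W\le C$. By Lemma~\ref{le:calc}(4),
\begin{equation}\label{eq:bprime}
 \|\Op(b')F\|_p\le C(\delta+e).
\end{equation}

To estimate $\Op(b)F$ we transport $b$ along $Y$. Let $\varphi_t$ be the flow
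of $Y$. The flow of $\widetilde Y$ is
$\Phi_t(x,\xi)=(\varphi_t(x),D\varphi_t(x)^{-T}\xi)$. For $0\le t\le1$ put
$b_t=b\circ\Phi_t$. As $\|D\varphi_t\|\le2$, this is a symbol, with
$\|b_t\|_N\le C\rho^{-N}$ and $\partial_tb_t=\widetilde Yb_t$. The norm
$\|\cdot\|_W$ is invariant under invertible linear changes of $\xi$, and so
$\|b_t\|_W\le C$. Thus $\|\Op(b_t)\|\le C(1+e)$.

Fix $x_0$, and let $v(t)=D\varphi_t(x_0)^{-1}V(\varphi_t(x_0))$. Its first two
derivatives are bounded uniformly in $x_0$. Because $r=\widetilde Yq$,
\[
 q(\Phi_t(x_0,\xi))=\xi\cdot v(t),\qquad r(\Phi_t(x_0,\xi))=\xi\cdot v'(t).
\]
Hence $b_t(x_0,\cdot)$ is supported in the set $\Omega_t$ of
Lemma~\ref{le:dec}, with $\delta/2$ in place of $\delta$. Let
$u_t=\Op(b_t)F$. Lemmas~\ref{le:dec}(2) and~\ref{le:calc}(4) give
\begin{equation}\label{eq:mean}
 \int_0^1\|u_t\|_p\,dt\le C(\delta^{-d-2}\rho^\theta+e).
\end{equation}
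On the other hand $\partial_tu_t=\Op(\widetilde Yb_t)F$. So by
Lemma~\ref{le:calc}(3),
\[
 \|\partial_tu_t-Yu_t\|_p\le\|\Op(b_t)YF\|_p+Ch\rho^{-N}\le C(1+e).
\]
We have
$\partial_t(u_t\circ\varphi_{-t})=(\partial_tu_t-Yu_t)\circ\varphi_{-t}$, and
the Jacobians of $\varphi_{\pm t}$ are bounded. Therefore
$\|u_0\|_p\le C\|u_t\|_p+Ct(1+e)$. Averaging over $0\le t\le\delta$ and using
\eqref{eq:mean}, we arrive at
\[
 \|\Op(b)F\|_p\le C\big(\delta^{-d-3}\rho^\theta+e/\delta+\delta\big).
\]
Here $\delta^{-d-3}\rho^\theta=\delta$ and $e/\delta\le e/\rho$. Together with
\eqref{eq:bprime} this proves the lemma.
\end{proof}

We can now prove the bilinear form of H\"ormander's theorem. Let
$S_h=\chi(|hD|)$. For a finite set $\cA$ of vector fields we write
$\|F\|_{\cA,p}=\|F\|_p+\sum_{V\in\cA}\|VF\|_p$.

\begin{Theorem}\label{thm:bilinear}
Let $\cA$ and $\cB$ be finite sets of vector fields, and let $K$ be a compact
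subset of an open set $U\subset\R^d$. Let $V_1,\dots,V_m$ be brackets
$[Y_1,[Y_2,\dots[Y_{l-1},Y_l]\dots]]$, $l\ge1$, of elements of $\cA\cup\cB$,
such that for some $c_0>0$
\begin{equation}\label{eq:horm}
 \sum_{i=1}^m|\xi\cdot V_i(x)|^2\ge c_0|\xi|^2,\qquad x\in U,\ \xi\in\R^d .
\end{equation}
Then there are $C,\varepsilon>0$ such that, whenever $\supp G\subset K$ and
$0<h\le1$,
\begin{equation}\label{eq:bilinear}
 |\langle F-S_hF,G\rangle|\le Ch^\varepsilon\|F\|_{\cA,p}\|G\|_{\cB,p'} .
\end{equation}
The constants depend on the vector fields only through bounds for them and
their derivatives, the number and lengths of the brackets, and $c_0$.
\end{Theorem}
\begin{proof}
Let $\|F\|_{\cA,p}\le1$ and $\|G\|_{\cB,p'}\le1$, and put
$\Lambda(a)=\langle\Op(a)F,G\rangle$. In this proof $a$ denotes a symbol which
vanishes for $|\xi|\ge2$. We call a vector field $V$ \emph{negligible} if there
are $C$ and $\varepsilon\in(0,\frac12]$, independent of $F$, $G$, $h$ and $a$,
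with
\[
 |\Lambda(a\sigma_V)|\le Ch^\varepsilon\|a\|_N .
\]
The elements of $\cA$ are negligible by Lemma~\ref{le:calc}(2). For those of
$\cB$ we first use Lemma~\ref{le:calc}(1), and then item (2) for $(X^*,p')$.

Suppose that $V$ is negligible, with exponent $\varepsilon$, and that
$Y\in\cA\cup\cB$. We claim that $[Y,V]$ is negligible. With $q$ and $r$ as in
Lemma~\ref{le:key}, and $\|a\|_N=1$, we write
\[
 a\,r=a\,r\,\chi(q/\rho)+a'q,\qquad a'=\rho^{-1}a\,r\,\phi(q/\rho),\qquad
 \phi(s)=\frac{1-\chi(s)}s .
\]
The function $\phi$ is bounded with all its derivatives. Hence
$\|a'\|_N\le C\rho^{-N-1}$, and so
$|\Lambda(a'q)|\le Ch^\varepsilon\rho^{-N-1}$.

If $Y\in\cA$, then the first term is estimated by Lemma~\ref{le:key}. If
$Y\in\cB$, then Lemma~\ref{le:calc}(1) and the evenness of $\chi$ give
\[
 \Lambda(a\,r\,\chi(q/\rho))
 =-\langle F,\Op(a^-r\,\chi(q/\rho))G\rangle+O(h\rho^{-N}),
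\]
and we use Lemma~\ref{le:key} for $(X^*,p')$. Let $\theta$ be the smaller of the
exponents for $(X,p)$ and $(X^*,p')$. In both cases
\[
 |\Lambda(a\,r)|\le C\big(\rho^{\theta/N}+h^\varepsilon\rho^{-N-1}\big).
\]
The choice $\rho=h^{\varepsilon/(2N+2)}$ proves the claim. By induction on
their length, $V_1,\dots,V_m$ are negligible.

Choose $\omega\in C_c^\infty(U)$ with $\omega=1$ on $K$, and let
$\psi(\xi)=\chi(|\xi|/2)-\chi(|\xi|)$. Since $\psi$ vanishes near $0$,
\eqref{eq:horm} shows that
\[
 a_i=\omega(x)\psi(\xi)\,\sigma_{V_i}\Big/\sum_j\sigma_{V_j}^2
\]
are symbols, and $\omega\psi=\sum_ia_i\sigma_{V_i}$. Consequently, for some
$\varepsilon>0$,
\[
 |\langle S_{h/2}F-S_hF,G\rangle|=|\Lambda(\omega\psi)|\le Ch^\varepsilon .
\]
Adding these estimates for $h,h/2,h/4,\dots$ gives \eqref{eq:bilinear}. At each
step the constants depend only on the stated quantities.
\end{proof}

For a Radon transform, the two functions in \eqref{eq:defT} are constant along
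the two foliations. So Theorem~\ref{thm:bilinear} applies to them.

\begin{Theorem}\label{thm:holder}
Let $(T_s)$ be a smooth family of Radon transforms which is curved at $s_0$,
and let $X$ have nontrivial type. Then there are $C,\varepsilon>0$ such that,
for $s$ and $s'$ near $s_0$,
\[
 \|T_s-T_{s'}\|_{L^p(M;X)\to L^p(M';X)}\le C|s-s'|^\varepsilon .
\]
\end{Theorem}
\begin{proof}
Near a point $z_0\in K$ choose coordinates, and choose frames $\cA_s$ of
$\ker d\alpha_s$ and $\cB_s$ of $\ker d\beta_s$ which depend smoothly on $s$
near $s_0$. By curvature and the Jacobi identity, finitely many brackets as in
Theorem~\ref{thm:bilinear} span the tangent space at $z_0$ when $s=s_0$. Hence
\eqref{eq:horm} holds on a neighbourhood $U$ of $z_0$, uniformly for $s$ near
$s_0$. Shrinking $U$ and cutting off the frames outside it, we may regard them
as vector fields on $\R^d$, $d=\dim Z$. By a partition of unity on $K$ we may
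assume that all $w_s$ are supported in one compact subset of such a set $U$. We
absorb the density of $Z$ into $w_s$.

Take $\omega\in C_c^\infty(U)$ equal to one on these supports. Let $f$ and $g$
be smooth and compactly supported, with $\|f\|_p\le1$ and $\|g\|_{p'}\le1$. Put
\[
 F_s=\omega\cdot(f\circ\alpha_s),\qquad G_s=w_s\cdot(g\circ\beta_s).
\]
Then $\langle T_sf,g\rangle=\langle F_s,G_s\rangle$. The fields in $\cA_s$
annihilate $f\circ\alpha_s$, so $\|F_s\|_{\cA_s,p}\le C$. Likewise
$\|G_s\|_{\cB_s,p'}\le C$. By Theorem~\ref{thm:bilinear}, uniformly in $s$,
\begin{equation}\label{eq:high}
 |\langle T_sf,g\rangle-\langle S_hF_s,G_s\rangle|\le Ch^\varepsilon .
\end{equation}

Since $\alpha_s$ is a submersion, there is a vector field $W$ on $U$, depending
smoothly on $s$, with $d\alpha_s(W)=\partial_{s_j}\alpha_s$. Thus
\[
 \partial_{s_j}F_s=\omega\,W(f\circ\alpha_s)
 =\dv(WF_s)-\dv(\omega W)\,(f\circ\alpha_s).
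\]
So $\partial_{s_j}F_s$ is a sum of functions of bounded $L^p$ norm and of first
derivatives of such functions. The same holds for $\partial_{s_j}G_s$ in
$L^{p'}$. As $S_h\partial_i$ and its transpose have norm at most $C/h$, we get
$|\nabla_s\langle S_hF_s,G_s\rangle|\le C/h$. Combined with \eqref{eq:high} this
gives
\[
 \|T_s-T_{s'}\|\le C\big(h^\varepsilon+|s-s'|/h\big),
\]
and we take $h=|s-s'|^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The transform $T_y$ given by $\alpha$, $\beta-y$ and $w$ is
$T_yf=Tf(\cdot+y)$. So \eqref{eq:smooth} follows from Theorem~\ref{thm:holder}
for small $y$, and it is trivial for the other $y$.

For the converse let $\kappa_y$ be the kernel of $T_y$, and let
$\Sigma=\supp\kappa_0$. This is a null set in $M\times\R^n$, because the
codimension is positive. Hence almost every section
$\Sigma_x\subset\R^n$ is a null set. As $\alpha$ is a submersion,
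\[
 \int_{\R^n}\kappa_y(\Sigma)\,dy=\int_Z|\Sigma_{\alpha(z)}|\,w(z)\,dz=0 .
\]
Thus $\|\kappa_y-\kappa_0\|\ge\kappa_0(\Sigma)>0$ for almost every $y$. If $X$
has trivial type, then by Lemma~\ref{le:trivial} $\|T_y-T\|$ does not tend to
zero as $y\to0$.
\end{proof}

Theorem~\ref{thm:A} is contained in the following statement.

\begin{Theorem}[Zero-two law for Radon transforms]\label{thm:zerotwo}
Let $(T_s)$ be a smooth stochastic family of Radon transforms, with mutually
singular kernels, which is curved at $s_0$. For a Banach space $X$, and with
norms taken on $L^p(M;X)$, the following are equivalent.
\begin{enumerate}
\item $\limsup_{s\to s_0}\|T_s-T_{s_0}\|<2$.
\item $\lim_{s\to s_0}\|T_s-T_{s_0}\|=0$.
\item The map $s\mapsto T_s$ is H\"older continuous near $s_0$.
\item $X$ has nontrivial type.
\end{enumerate}
If they fail, then $\|T_s-T_{s'}\|=2$ for all $s\neq s'$.
\end{Theorem}
\begin{proof}
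Item 4 implies item 3 by Theorem~\ref{thm:holder}. Clearly item 3 implies
item 2, and item 2 implies item 1. The kernels are mutually singular
probability measures, so $\|\kappa_s-\kappa_{s'}\|=2$ for $s\ne s'$. If $X$ has
trivial type, then Lemma~\ref{le:trivial} gives $\|T_s-T_{s'}\|\ge2$. Equality
holds because the operators are contractions.
\end{proof}

\begin{corollary}\label{cor:spheres}
Let $M$ be a closed Riemannian manifold of dimension $n\ge2$. Then
Theorem~\ref{thm:zerotwo} applies to the spherical means $\cM_t$, for $t$
strictly between $0$ and the injectivity radius.
\end{corollary}
\begin{proof}
Let $Z$ be the unit tangent bundle, with normalized Liouville measure and
geodesic flow $g_t$. Let $\beta:Z\to M$ be the projection, and
$\alpha_t=\beta\circ g_t$. This is a stochastic family with $T_t=\cM_t$. Its
kernels are carried by the disjoint sets $\{\operatorname{dist}(x,y)=t\}$.

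The bundles $\ker d\beta$ and $\ker d\alpha_t$ have rank $n-1$. They lie in the
contact distribution, which has rank $2n-2$ and is invariant under $g_t$. Their
intersection is trivial, since there are no conjugate points at distance $t$.
So they span the contact distribution. For $n\ge2$ this distribution and its
first brackets span $TZ$. Hence the family is curved at $t$.
\end{proof}

\section{Similar laws on Lie groups}\label{sec:3}

So far our operators acted on spaces of functions. We now consider arbitrary
representations of a connected Lie group $\GG$, for which curvature becomes an
algebraic condition. A scaling argument then turns the local law into a law at
infinity.

Let $P$ be a connected real analytic manifold. We call a real analytic map
$\gamma:P\to\GG$ \emph{generating} if its image lies in no coset $Hg$ of a
proper connected Lie subgroup $H$, closed or not. This is the kind of condition
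used by Ricci and Stein \cite{RS} in the scalar theory. For a strongly
continuous representation $\pi$ and a measure $\mu$ we write
$\pi(\mu)x=\int\pi(g)x\,d\mu(g)$.

A \emph{homogeneous group} is a simply connected nilpotent Lie group with
automorphisms $\delta_R$, $R>0$, which act on its Lie algebra $\mathfrak g$ as
$R^D$, where $D$ is diagonalizable with positive eigenvalues.

\begin{Theorem}\label{thm:group}
Let $\gamma:P\to\GG$ be generating, and let $w\in C_c^\infty(P)$ be a
probability density. Let $\pi$ be a strongly continuous representation of $\GG$
on a Banach space $X$ of nontrivial type.
\begin{enumerate}
\item Let $\gamma_s:P\to\GG$ be a smooth family with $\gamma_{s_0}=\gamma$, and
 let $\mu_s$ be the image of $w\,du$ under $\gamma_s$. Then $s\mapsto\pi(\mu_s)$
 is H\"older continuous near $s_0$ in the operator norm.
\item Let $\GG$ be homogeneous and $\pi$ uniformly bounded. Let $\nu_R$ be the
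 image of $w\,du$ under $\delta_R\circ\gamma$. Then there is an $\varepsilon>0$
 such that for every $g\in\GG$
 \begin{equation}\label{eq:infty}
  \|\pi(\nu_R)(\pi(g)-I)\|=O(R^{-\varepsilon}),\qquad R\to\infty .
 \end{equation}
 If $X$ is also reflexive, then $\pi(\nu_R)$ converges strongly to a projection
 onto the invariant vectors. This last assertion holds for every probability
 density $w\in L^1(P)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
\emph{Item 1.} Take a real $\omega\in C_c^\infty(\GG)$, $\omega\ne0$. On
$Z=\GG\times P$ put $\alpha_s(g,u)=g\gamma_s(u)$ and $\beta(g,u)=g$, with the
weight $\omega(g)w(u)$. Then
\[
 T_sf(g)=\omega(g)\int_Pf(g\gamma_s(u))\,w(u)\,du .
\]
We check that this family is curved at $s_0$. In analytic coordinates near
$u_0\in P$ let $A_i(u)=\partial_i\gamma(u)\gamma(u)^{-1}\in\mathfrak g$,
regarded as a left invariant vector field on $\GG$. The fields $\partial_i$ are
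tangent to the fibres of $\beta$, and the fields $\partial_i-A_i(u)$ to those of
$\alpha_{s_0}$. The Lie algebra which they generate contains all $\partial_i$,
all $A_i$, all $u$-derivatives of the $A_i$, and their brackets. So at
$(g,u_0)$ it spans $\mathfrak h\oplus T_{u_0}P$, where $\mathfrak h$ is the
subalgebra generated by the Taylor coefficients of the $A_i$ at $u_0$. By
analyticity and connectedness, the form $d\gamma\,\gamma^{-1}$ takes its values
in $\mathfrak h$ on all of $P$. Hence $\gamma(P)\subset H\gamma(u_0)$, where $H$
is the connected subgroup with Lie algebra $\mathfrak h$. Since $\gamma$ is
generating, $\mathfrak h=\mathfrak g$.

Let $L\subset\GG$ be a symmetric compact set which contains $\supp\omega$, and
also $\supp\omega\cdot\gamma_s(\supp w)$ for $s$ near $s_0$. For $x\in X$ put
$f(g)=1_L(g)\pi(g)x$. Then $T_sf(g)=\omega(g)\pi(g)\pi(\mu_s)x$. So
Theorem~\ref{thm:holder} with $p=2$ gives
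\begin{equation}\label{eq:transfer}
 \|\pi(\mu_s)-\pi(\mu_{s'})\|\le C\sup_{g\in L}\|\pi(g)\|^2\,|s-s'|^\varepsilon .
\end{equation}
Here $C$, $\varepsilon$, $L$ and the neighbourhood of $s_0$ do not depend on
$\pi$.

\emph{Item 2.} We apply \eqref{eq:transfer} to $\gamma_s=\gamma\cdot\exp(s)$,
$s\in\mathfrak g$, and to the representations $\pi\circ\delta_R$, which all have
the same bound. For small $s$ and all $R$ this gives
\[
 \|\pi(\nu_R)(\pi(\delta_R\exp s)-I)\|\le C|s|^\varepsilon .
\]
Taking $s=R^{-D}\log g$ we obtain \eqref{eq:infty}, with another $\varepsilon$.

The group $\GG$ is amenable. So if $X$ is reflexive, then by the mean ergodic
theorem \cite{Eberlein} it is the direct sum of the invariant vectors and the
closed span of the vectors $\pi(g)x-x$. The uniformly bounded operators
$\pi(\nu_R)$ fix the first summand, and by \eqref{eq:infty} they tend to zero
strongly on the second. A density in $L^1(P)$ is an $L^1$ limit of smooth
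compactly supported ones, and $\pi(\nu_R)$ depends continuously on $w\in L^1$,
uniformly in $R$.
\end{proof}

For example, if $A$ and $B$ generate $\mathfrak g$, then
$\gamma(t,u)=\exp(tA)\exp(uB)$ is generating. Thus one smooth average along $A$
and one along $B$ suffice to make $g\mapsto\pi(g)\pi(\mu)$ locally H\"older
continuous in norm, however large the dimension of $\GG$ is. If $\GG$ is
nilpotent, we may also apply item 2 to the curve $\exp(tA)\exp(t^2B)$ in a free
nilpotent group. It follows that
\[
 \frac1R\int_0^R\pi(\exp tA)\,\pi(\exp t^2B)\,dt
\]
converges strongly as $R\to\infty$, for every uniformly bounded strongly
continuous representation on a superreflexive space.

\subsection{Wave and transport equations}

We now return to cosine families. Let $M$ be a closed Riemannian manifold of
dimension three. Let $S(t)=\int_0^t\cos(\tau\sqrt{-\Delta})\,d\tau$ be the sine
family of its Laplace--Beltrami operator. In contrast to \eqref{eq:SZ}, its
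norm continuity is decided by the geometry of $X$.

\begin{Theorem}
There is a $t_0>0$ such that $S(t)$ is bounded on $L^p(M;X)$ for $0<t<t_0$ and
every Banach space $X$. If $X$ has nontrivial type, then $S$ is locally
H\"older continuous on $(0,t_0)$ in the operator norm. Otherwise it is norm
continuous at no point of $(0,t_0)$.
\end{Theorem}
\begin{proof}
By Hadamard's construction of the fundamental solution \cite[Chapter 4]{Fri},
there is a $t_0>0$, smaller than the injectivity radius, such that for
$0<t<t_0$
\[
 S(t)f(x)=\int_{S_xM}w(t,x,v)f(\exp_xtv)\,dv
 +\int_{\operatorname{dist}(x,y)<t}k(t,x,y)f(y)\,dy .
\]
Here $w$ is smooth and positive, and $k$ is smooth up to the boundary
$\operatorname{dist}(x,y)=t$. By Schur's test, the second term is bounded and
locally Lipschitz continuous in $t$, for every $X$. The first term is a smooth
family of Radon transforms, which is curved by the proof of
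Corollary~\ref{cor:spheres}. So Theorem~\ref{thm:holder} applies if $X$ has
nontrivial type. For $s\ne t$, the total variation of the kernel of $S(s)-S(t)$
is at least the mass of the singular part of the kernel of $S(t)$. Hence the
last assertion follows from Lemma~\ref{le:trivial}.
\end{proof}

Finally, Theorem~\ref{thm:bilinear} contains a Banach space valued version of
the velocity averaging lemma \cite{GLPS}, with variable coefficients.

\begin{Theorem}
Let $V=\sum_iV_i(x,v)\partial_{x_i}$ be a smooth vector field on
$\R^n\times\R^k$, bounded with all its derivatives, and let
$\psi\in C_c^\infty(\R^n\times\R^k)$. Suppose that
$V,\partial_{v_1},\dots,\partial_{v_k}$ satisfy H\"ormander's condition on
$\supp\psi$. If $X$ has nontrivial type, then there are $C,\varepsilon>0$ such
that, for every $F\in C_c^\infty(\R^n\times\R^k;X)$, the average
$\varrho=\int\psi F\,dv$ satisfies
\[
 \|\varrho(\cdot+y)-\varrho\|_p\le C|y|^\varepsilon(\|F\|_p+\|VF\|_p).
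\]
\end{Theorem}
\begin{proof}
Let $\|F\|_p+\|VF\|_p=1$ and $\varrho_h=\int\psi\,S_hF\,dv$. We apply
Theorem~\ref{thm:bilinear} with $\cA=\{V\}$,
$\cB=\{\partial_{v_1},\dots,\partial_{v_k}\}$ and $G(x,v)=\psi(x,v)g(x)$. Since
$\|G\|_{\cB,p'}\le C\|g\|_{p'}$, this gives
$\|\varrho-\varrho_h\|_p\le Ch^\varepsilon$. Moreover
$\|\nabla\varrho_h\|_p\le C/h$. For $|y|\le1$ we take $h=|y|^{1/2}$, and for
$|y|>1$ there is nothing to prove.
\end{proof}

\end{document}
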